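\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\Rm}{\mathrm{Rm}}

\title[Harmonic, visual and Gibbs measures]{Harmonic, visual and Gibbs measures on manifolds with a hyperbolic cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider finite volume manifolds of pinched negative curvature and dimension at least three which have a cusp of constant curvature. We prove that the harmonic measure of Brownian motion, the visual measure and the Patterson--Sullivan measure are pairwise singular, unless the curvature is constant everywhere. This establishes the analogues of the conjectures of Sullivan and Katok for these manifolds, with no restriction on the pinching constants or on the topology. We obtain similar results for Gibbs densities.
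\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete manifold of pinched negative curvature, with universal cover $X$ and fundamental group $\Gamma$. Three natural measure classes live on the sphere at infinity $\partial X$:

\begin{itemize}
\item the \emph{visual class} $\nu_V$, which is the image of the round measure on a unit tangent sphere and corresponds to the Liouville measure;
\item the \emph{Patterson--Sullivan class} $\kappa_0$, which corresponds to the Bowen--Margulis measure and is the Gibbs density $\kappa_F$ of the potential $F=0$;
\item the \emph{harmonic class} $\nu_H$, which is the law of the limit point of Brownian motion on $X$.
\end{itemize}

They agree when $M$ is locally symmetric of finite volume. The basic problem is whether any two of them can agree for another reason. For closed manifolds, the comparison of $\nu_V$ with $\kappa_0$ is Katok's entropy conjecture \cite{K82}, and that of $\nu_V$ with $\nu_H$ is Sullivan's conjecture \cite{Su}. Ledrappier \cite{Le} showed that the equivalence of $\nu_H$ and $\kappa_0$ is the equality case of the inequality between entropy, drift and growth for Brownian motion. Gekhtman and Tiozzo \cite{GT} record this third comparison as an open problem in dimension at least three.

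For random walks on $\Gamma$ with superexponential moment, it is proved in \cite{GT} that a cusp makes the hitting measure singular to every Gibbs density. The reason is that the Green metric and the Riemannian metric grow at different rates along a parabolic subgroup. Brownian motion has no such mismatch, as hyperbolic manifolds with cusps show. We prove that a cusp nevertheless detects the curvature of the whole manifold.

Throughout the paper, $M$ is connected, complete, of finite volume and of dimension $n\geq 3$. Its curvature is pinched between two negative constants, and every covariant derivative of its curvature tensor is bounded. A \emph{hyperbolic cusp} of $M$ is an end which is isometric to a cusp of a manifold of constant curvature.

\begin{theorem}\label{T:main}
Suppose that $M$ has a hyperbolic cusp. Then the following conditions are equivalent.
\begin{enumerate}
\item The curvature of $M$ is constant.
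\item The classes $\nu_H$ and $\kappa_0$ are not mutually singular.
\item The classes $\nu_H$ and $\nu_V$ are not mutually singular.
\item The classes $\nu_V$ and $\kappa_0$ are not mutually singular.
\end{enumerate}
\end{theorem}

The metric need not be close to a hyperbolic one. Nothing is assumed about the pinching constants, the topology of $M$ or the shape of its other ends. For instance, the theorem applies to every negatively curved metric of finite volume which is hyperbolic outside a compact set.

\begin{corollary}\label{C:Katok}
If $M$ has a hyperbolic cusp, then the Liouville measure has maximal entropy for the geodesic flow if and only if the curvature is constant.
\end{corollary}

The proof also applies to Gibbs densities. By a \emph{potential} we mean a smooth function $F:T^1M\to\R$, bounded together with all its derivatives, which satisfies $F(-v)=F(v)$ and is constant over the hyperbolic cusp.

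\begin{theorem}\label{T:Gibbs}
Suppose that $M$ has a hyperbolic cusp and does not have constant curvature. Then every Gibbs density $\kappa_F$ of a potential $F$ is singular to $\nu_V$. If $n\geq4$, it is also singular to $\nu_H$.
\end{theorem}

For closed surfaces, the three comparisons were settled by Katok \cite{K82,K88} and Ledrappier \cite{Le} using conformal uniformization. In higher dimension, Katok's conjecture was proved near real and complex hyperbolic metrics by Humbert \cite{Hu}. A proof for all closed manifolds appears in the recent preprint \cite{OAI}. We do not use these results. We know of no earlier theorem in the literature which, in dimension at least three, deduces constant curvature from condition (2) or (3) alone.

For finitely supported random walks on cocompact Fuchsian groups, singularity with respect to Lebesgue measure was recently proved by B\'enard \cite{Be} and Kosenko--Tiozzo \cite{KT}. Bogachev \cite{Bo} extended this to lattices with a convex cocompact subgroup of codimension one. We borrow from \cite{KT} the idea of comparing the Na\"im kernel with a geometric kernel by a Fourier transform along an abelian subgroup. Here the subgroup is the lattice $\Lambda$ of translations of the cusp.

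\medskip
Our argument compares long excursions into the cusp. A Brownian excursion forgets where it entered, modulo $\Lambda$. As a consequence, the Na\"im kernel can be interpolated from its values on one $\Lambda$-orbit (Section \ref{S:interp}). This is a form of the Liouville theorems for periodic operators of Avellaneda--Lin \cite{AL} and Kuchment--Pinchover \cite{KP}. A geodesic from $\eta$ to $\xi$, by contrast, remembers matrices $A(\eta)$ and $A(\xi)$ which describe the horospheres centered at its endpoints. These two matrices interact at the fourth order of an asymptotic expansion (Section \ref{S:geod}), and the interaction is incompatible with interpolation unless $A$ is constant (Section \ref{S:const}). If $A$ is constant, the Anosov splitting is smooth. We then conclude in Section \ref{S:rigid} by the method of Kanai \cite{Kan} (see also \cite{BFL}) and by volume rigidity, used as in \cite{Ha}.

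The cusp is essential to the proof. We obtain nothing for closed manifolds, or for manifolds none of whose cusps has constant curvature.

\section{Background}

\subsection{Notation}
We put $d=n-1$ and assume that the curvature lies in $[-\sigma_1^2,-\sigma_0^2]$. The geodesic flow is $g^s$, and $v^\pm$ are the endpoints of a vector $v$. The space $\G$ of oriented geodesics of $X$ carries its usual symplectic form $\omega$.

We write $\Sym$ for the space of real symmetric $d\times d$ matrices, and $a(\theta)=\theta\cdot a\theta$ for $a\in\Sym$. For a unit vector $\theta$, let $R_\theta=I-2\theta\theta^T$. A family of functions is \emph{uniformly smooth} if its derivatives of each order $\geq1$ are uniformly bounded.

\subsection{The cusp}
We scale the metric so that the cusp has curvature $-1$. It lifts to a horoball $H\subset X$, centered at a point $p$, which we identify with
$$H=\{(y,t)\in\R^d\times\R: t\geq 1/2\},\qquad ds^2=(|dy|^2+dt^2)/t^2.$$
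The stabilizer of $p$ contains a lattice $\Lambda$ of translations of $\R^d$. We put $\Lambda^*=\{w: w\cdot\Lambda\subset2\pi\mathbb Z\}$.

The function $t$ extends to $X$ so that $-\log t$ is a Busemann function of $p$. The function $y$ extends to a map $\pi:X\to\R^d$ which is constant on geodesics ending at $p$. We use $\pi$ to identify $\partial X\setminus\{p\}$ with $\R^d$. For $\xi\in\R^d$, let $z_\xi=(\xi,1)\in H$, and let $\beta_\xi$ be the Busemann function of $\xi$ which vanishes at $z_\xi$. Finally, $\Sigma_j=\{t=j\}$.

\subsection{Gibbs densities and the visual class}
Let $F$ be a potential, equal to a constant $F_0$ over $H$, and let $v_F$ be its pressure. Put
$$\beta^F_\xi(z)=\lim_{w\to\xi}\Big(\int_z^w(F-v_F)-\int_{z_\xi}^w(F-v_F)\Big).$$
A Gibbs density is a $\Gamma$-equivariant family of finite measures $\kappa_z$ on $\partial X$ with $d\kappa_z/d\kappa_{z'}(\xi)=\exp(\beta^F_\xi(z)-\beta^F_\xi(z'))$; see \cite{PPS}. It defines a $\Gamma$-invariant measure on $\G$, called a \emph{current}. With respect to the square of the measure $e^{-\beta^F_\xi(z)}d\kappa_z(\xi)$ on $\R^d$, this current has density
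$$\Theta_F(\xi,\eta)=\exp\big(\beta^F_\xi(z)+\beta^F_\eta(z)\big),$$
where $z$ is any point of the geodesic from $\eta$ to $\xi$. Restricting the Poincar\'e series to $\Lambda$ shows that $v_F-F_0\geq d/2$.

We use two standard facts about Anosov flows; see \cite{LMM}, \cite{Br} and \cite[Chapter 7]{PPS}. Their proofs need only uniform hyperbolicity and uniform bounds on the derivatives of the flow, which hold under our assumptions.

\begin{itemize}
\item[(R1)] The functions $\beta_\xi$ and $\beta_\xi^F$ are uniformly smooth, and they depend continuously on $\xi$.
\item[(R2)] The two foliations of $\G$ by fibers of the endpoint maps are absolutely continuous. The Jacobian of an endpoint map on smooth transversals is given by a nonvanishing continuous $d$-form which annihilates the leaves. The conditional densities of $|\omega^d|$ on the leaves have uniformly smooth logarithms.
\end{itemize}

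In particular, $\nu_V$ is the Lebesgue class on $\R^d$. We write $\Theta_V$ for the density of the Liouville current $|\omega^d|$ with respect to $d\xi\,d\eta$. This current is ergodic by Hopf's argument.

\subsection{Brownian motion}
Let $G$ be the Green function of $X$. We recall the following from Anderson--Schoen \cite{AS} and Ancona \cite{An}. The Martin boundary is $\partial X$. The Martin kernel with pole $\eta$ tends to zero on $\partial X\setminus\{\eta\}$. The boundary Harnack principle holds: if two positive harmonic functions vanish on an open subset of $\partial X$, then their ratio extends continuously to it, and is locally comparable to its value at an interior reference point.

Let $K_p$ be a Martin kernel with pole $p$. Each $\lambda\in\Lambda$ multiplies it by a constant. This constant is $1$ by Harnack's inequality, since $d(z,\lambda z)\to0$ as $t(z)\to\infty$. Define
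$$f_\eta(z)=\lim_{w\to\eta}\frac{G(z,w)}{K_p(w)},\qquad \Theta_H(\xi,\eta)=\lim_{z\to\xi}\frac{f_\eta(z)}{K_p(z)}.$$
This is the \emph{Na\"im kernel}, normalized at $p$. It is positive, symmetric, $\Lambda$-invariant and continuous off the diagonal. By the boundary Harnack principle at $p$,
\begin{equation}\label{E:norm}
\Theta_H(\xi,\eta)/\Theta_H(\xi',\eta)\to1\qquad\text{as }\eta\to p.
\end{equation}
The harmonic current is $\Gamma$-invariant and has density $\Theta_H$ with respect to the square of a measure in the class $\nu_H$. It is ergodic, because Brownian motion on $M$ is recurrent (Kaimanovich \cite{Kai}).

\section{Geodesics through the cusp}\label{S:geod}

A geodesic which crosses $\Sigma_1$ upwards follows a Euclidean semicircle or a vertical line inside $H$. Let $u\in\R^d$ be the initial foot of this semicircle or line, and let $k=\dot y/t^2$ be its conserved momentum. Then $(u,k)$ are symplectic coordinates on $\G$. If $k\neq0$, the final foot is $u+2k/|k|^2$.

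For $y\neq 0$, put $L(y)=2\log|y|$ and
$$k(y)=\nabla L=2y/|y|^2,\qquad r(y)=\Hess L=\tfrac12|k|^2I-kk^T=\tfrac12|k|^2R_{y/|y|}.$$
We will often use that, for $a\in\Sym$,
\begin{equation}\label{E:rules}
\nabla_y\big(a(k)\big)=2rak,\qquad \tr(ar)=\big(\tfrac12(\tr a)I-a\big)(k).
\end{equation}

\begin{lemma}\label{L:leaves}
There is $k_0>0$ such that, for each $\xi\in\R^d$, the nearly vertical geodesics issuing from $\xi$ form a graph $u=u_\xi(k)$ over $|k|<k_0$. The maps $u_\xi$ are uniformly smooth, $u_{\xi+\lambda}=u_\xi+\lambda$, and
$$u_\xi(k)=\xi-A(\xi)k+O(|k|^2),\qquad A(\xi)=\tfrac12I-\big(\Hess\beta_\xi(z_\xi)+I\big)^{-1}.$$
Here the Hessian is restricted to the horizontal plane. The map $A:\R^d\to\Sym$ is continuous and $\Lambda$-periodic.
\end{lemma}

\begin{proof}
The geodesic from $\xi$ through $(y,1)$ has
$$k=\partial_y\beta_\xi(y,1),\qquad u=y-\frac{k}{1+\sqrt{1-|k|^2}}.$$
At $y=\xi$ we have $k=0$ and $\partial k/\partial y=\Hess\beta_\xi+I\geq I$, where the second term comes from the Christoffel symbols. Now apply (R1) and the inverse function theorem.
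\end{proof}

When $|\xi-\eta|$ is large, the contraction principle gives a unique solution, with $k$ small, of
\begin{equation}\label{E:match}
z=u_\xi(-k)-u_\eta(k),\qquad k=k(z).
\end{equation}
The geodesic $(u_\eta(k),k)$ then leaves $H$ along the reverse of the geodesic $(u_\xi(-k),-k)$. It is therefore the geodesic from $\eta$ to $\xi$.

\begin{proposition}\label{P:kernels}
For $|\xi-\eta|$ large, and up to a constant factor, $\Theta_F$ and $\Theta_V$ have the form
\begin{equation}\label{E:form}
\Theta(\xi,\eta)=|z|^{-2h}\,e^{\varphi_\xi(-k)+\varphi_\eta(k)}\det\big(I+r(z)(u_\xi'(-k)+u_\eta'(k))\big)^{-\varepsilon},
\end{equation}
with $z,k$ as in \eqref{E:match}. The functions $\varphi_\xi$ are uniformly smooth, continuous and periodic in $\xi$, and vanish at $0$. Moreover:
\begin{itemize}
\item[(a)] For $\Theta_F$ we have $\varepsilon=0$ and $h=v_F-F_0\geq d/2$. If $F=0$, then $\varphi_\xi(k)=\frac h2A(\xi)(k)+O(|k|^3)$.
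\item[(b)] For $\Theta_V$ we have $\varepsilon=1$ and $h=d$. For $w\in\Lambda^*\setminus\{0\}$ and small $k$,
\begin{equation}\label{E:div}
\int_{\R^d/\Lambda}e^{-iw\cdot u_\xi(k)}e^{\varphi_\xi(k)}\,d\xi=0.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
(a) Let $B_u(y,t)=\log\big((|y-u|^2+t^2)/t\big)$ be the hyperbolic Busemann function of $u$. Inside $H$, the function $\beta^F_\xi+hB_{u_\xi(k)}$ is constant along the geodesic $(u_\xi(k),k)$. Call its value $\varphi_\xi(k)$. Since $B_u+B_{u'}=2\log|u-u'|$ on the semicircle with feet $u,u'$, we get \eqref{E:form}.

If $F=0$, then $\beta_\xi^F=-h\beta_\xi$. Along the geodesic, $\nabla\beta_\xi=\nabla B_u$ and $\partial_uB_u=-k$. Hence $d\varphi_\xi=-h\,k\cdot du_\xi$, which gives the stated expansion.

(b) Let $e^{\varphi_\xi(k)}$ be the Jacobian of the holonomy $\xi\mapsto u_\xi(k)$. This holonomy induces a homeomorphism of $\R^d/\Lambda$, which proves \eqref{E:div}. We have $du\,dk=e^{\varphi_\xi(k)}d\xi\,dk$, so $\varphi_\xi$ is uniformly smooth by (R2).

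In the coordinates $(u,k)$ of the geodesic from $\eta$ to $\xi$, the final foot has differential $du+r(z)^{-1}dk$. The two $d$-forms of (R2) are therefore
$$e^{-\varphi_\eta(k)}\bigwedge\big(du-u_\eta'(k)dk\big),\qquad e^{-\varphi_\xi(-k)}\bigwedge\big(du+(r(z)^{-1}+u_\xi'(-k))dk\big).$$
By Fubini's theorem, the absolute value of their product is $d\xi\,d\eta$. Since $|\det r(z)|=2^d|z|^{-2d}$, this gives \eqref{E:form}.
\end{proof}

For any function of the form \eqref{E:form}, with arbitrary real $h$ and $\varepsilon$, write
$$\varphi_\xi(k)=b(\xi)\cdot k+C(\xi)(k)+O(|k|^3),\qquad Q=C-hA+\varepsilon\big(\tfrac12(\tr A)I-A\big).$$

\begin{lemma}\label{L:expansion}
Put $y=\xi-\eta$, $k=k(y)$, $r=r(y)$, $S=A(\xi)+A(\eta)$ and $\bar Q=Q(\xi)+Q(\eta)$. Then, uniformly as $y\to\infty$,
\begin{equation}\label{E:exp2}
\log\Theta=-hL(y)+(b(\eta)-b(\xi))\cdot k+\bar Q(k)+O(|y|^{-3}).
\end{equation}
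If $b$ is constant, then
\begin{equation}\label{E:exp4}
\begin{split}
\log\Theta={}&-hL(y)+\bar Q(k)+2\bar Qk\cdot rSk+\tfrac h2Sk\cdot rSk+\tfrac\varepsilon2\tr(rSrS)\\
&+E_\xi(k)+E'_\eta(k)+O(|y|^{-5}).
\end{split}
\end{equation}
Here $E_\xi$ and $E'_\xi$ are sums of a cubic and a quartic form, with coefficients continuous and periodic in $\xi$.
\end{lemma}

\begin{proof}
We have $z=y+O(|y|^{-1})$ and $k(z)=k+O(|y|^{-3})$, so \eqref{E:exp2} follows from \eqref{E:form} and \eqref{E:rules}. If $b$ is constant, it cancels in \eqref{E:form}.

The Taylor coefficients of $u_\xi,u_\eta$ of order $\geq2$, and those of $\varphi_\xi,\varphi_\eta$ of order $\geq3$, first affect $\log\Theta$ at order $|y|^{-3}$. Their products with one another, or with $A$ or $C$, are $O(|y|^{-5})$. They thus account for $E_\xi+E'_\eta$, and we may discard them. Then
$$z=y+Sk+SrSk+O(|y|^{-5}),\qquad k(z)=k+rSk+O(|y|^{-5}).$$
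By \eqref{E:rules}, up to $O(|y|^{-5})$,
$$\log\Theta=-hL(z)+(\bar Q+hS)(k(z))+\tfrac\varepsilon2\tr(rSrS).$$
To the same accuracy,
\begin{align*}
L(z)&=L(y)+S(k)+\tfrac32Sk\cdot rSk,\\
(\bar Q+hS)(k(z))&=(\bar Q+hS)(k)+2(\bar Q+hS)k\cdot rSk.
\end{align*}
Substituting gives \eqref{E:exp4}.
\end{proof}

\begin{lemma}\label{L:currents}
Suppose that two of the classes $\nu_H,\nu_V,\kappa_F$ are not mutually singular. Then their kernels are proportional on the set where $|\xi-\eta|$ is large.
\end{lemma}

\begin{proof}
Call the currents $J_i=\Theta_i\,m_i\otimes m_i$. One of them, say $J_1$, is ergodic, and hence so is $m_1$. Thus $m_1$ is equivalent to the restriction of $m_2$ to a $\Gamma$-invariant set $Y$. The restriction of $J_2$ to $Y\times Y$ is invariant and equivalent to $J_1$, so it is a multiple of $J_1$.

It follows that $q=\Theta_1/\Theta_2$ is $m_1\otimes m_1$-almost everywhere the product of a function of $\xi$ and a function of $\eta$. Since $m_1$ has full support, continuity gives
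$$q(\xi,\eta)q(\xi',\eta')=q(\xi,\eta')q(\xi',\eta)$$
whenever all four pairs are far apart. All our kernels satisfy \eqref{E:norm}. Letting $\eta'\to p$, we find that $q(\xi,\eta)$ does not depend on $\xi$. By symmetry it is constant.
\end{proof}

\section{An interpolation theorem}\label{S:interp}

The next result uses no assumption on the measure classes. We set $\Theta_H(\eta,\eta)=0$.

\begin{proposition}\label{P:interp}
For every $\xi\in\R^d$ there is a rapidly decreasing real sequence $(\psi_\mu)_{\mu\in\Lambda}$ with the following property. For every $\eta\in\R^d$ and every $N$,
$$\Theta_H(\xi+\lambda,\eta)-\sum_{\mu\in\Lambda}\psi_\mu\,\Theta_H(\mu+\lambda,\eta)=O(|\lambda|^{-N})\qquad\text{as }\lambda\to\infty\text{ in }\Lambda.$$
\end{proposition}

\begin{proof}
For $z\in D=\{t<2\}$, let $\varpi_z$ be the subprobability measure on $\Sigma_2\cong\R^d$ which describes the first hit of Brownian motion from $z$. The function $t^{\sigma_0d}$ is superharmonic, so $\varpi_z$ has mass at most $(t(z)/2)^{\sigma_0d}$. By Lemma \ref{L:tails} in the appendix, $\varpi_z$ has uniformly exponential tails about $\pi(z)$.

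Fix $\eta$. Let $f$ be the restriction of $f_\eta$ to $\Sigma_2$, and put
$$f^0(z)=f_\eta(z)-\int f\,d\varpi_z\geq0,\qquad z\in D.$$
Outside $O=\{|\pi-\eta|<1,\ t<1\}$, the function $f_\eta$ is bounded and vanishes at infinity. So there $f^0(z)$ is at most a constant times the probability of reaching $O$ before $\Sigma_2$. By Lemma \ref{L:tails}, it decays exponentially in $|\pi(z)-\eta|$.

By the boundary Harnack principle, $\varpi_z/K_p(z)$ converges as $z\to\xi$ to a nonzero measure $q_\xi\leq C\varpi_{z_\xi}$. Similarly, for $\lambda$ large, the limit of $f^0/K_p$ at $\xi+\lambda$ is at most $Cf^0(z_{\xi+\lambda})$. Hence
\begin{equation}\label{E:bdry}
\Theta_H(\xi+\lambda,\eta)=\int f(y+\lambda)\,dq_\xi(y)+O(e^{-c|\lambda|}).
\end{equation}

Define $P^+\phi(y)=\int\phi\,d\varpi_{(y,1)}$. This operator has norm at most $2^{-\sigma_0d}<1$ on bounded functions. Let $P^-$ be the hitting operator of $\Sigma_1$ from $\Sigma_2$. It involves only the hyperbolic metric on $H$. It is convolution by a probability measure whose Fourier transform is
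$$\chi(\zeta)=2^{d/2}K_{d/2}(2|\zeta|)/K_{d/2}(|\zeta|),$$
where $K_{d/2}$ is the modified Bessel function. The function $\chi$ is smooth away from $0$, and it decays exponentially with all its derivatives. Since $f_\eta$ is bounded on $\{t\geq1\}$,
\begin{equation}\label{E:renewal}
f=P^-(f^0+P^+f),
\end{equation}
where $f^0$ is restricted to $\Sigma_1$. Thus $f=\sum_{j\geq0}(P^-P^+)^jP^-f^0$. The operators $P^\pm$ are positive and commute with $\Lambda$, so $\sum_\lambda f(y+\lambda)$ is bounded.

For $\zeta\in\R^d$, put
$$f_\zeta(y)=\sum_{\lambda}f(y+\lambda)e^{-i\zeta\cdot(y+\lambda)},\qquad P^\pm_\zeta=e^{-i\zeta\cdot y}P^\pm e^{i\zeta\cdot y},$$
and define $f^0_\zeta$ in the same way as $f_\zeta$. We work in the Banach space of bounded periodic Borel functions. There $\|P_\zeta^-\|\leq1$ and $\|P^+_\zeta\|\leq2^{-\sigma_0d}$, and \eqref{E:renewal} becomes
$$f_\zeta=P^-_\zeta(f^0_\zeta+P^+_\zeta f_\zeta).$$
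By the exponential tails, $f^0_\zeta$ and $P^+_\zeta$ are smooth in $\zeta$. The operator $P^-_\zeta$ multiplies $e^{iw\cdot y}$ by $\chi(\zeta+w)$, so it is smooth for $\zeta\notin\Lambda^*$. Therefore $f_\zeta$ is smooth for $\zeta\notin\Lambda^*$.

Near $\zeta=0$, only the multiplier with $w=0$ is singular. Replace it by $1$, and call the resulting operator $\widetilde P_\zeta$. It is smooth in $\zeta$ and equals $P_0^-$ at $\zeta=0$. The range of $P^-_\zeta-\widetilde P_\zeta$ consists of constants. Hence, for small $\zeta$ and some scalar $c_\eta(\zeta)$,
$$f_\zeta=(1-\widetilde P_\zeta P^+_\zeta)^{-1}\widetilde P_\zeta f^0_\zeta+c_\eta(\zeta)\,e_\zeta,\qquad e_\zeta=(1-\widetilde P_\zeta P^+_\zeta)^{-1}1.$$
The first term is smooth in $\zeta$. The function $e_\zeta$ is smooth in $\zeta$, does not depend on $\eta$, and satisfies $e_0\geq1$.

By \eqref{E:bdry}, the absolutely convergent series $\widehat\Theta_\xi(\zeta)=\sum_\lambda\Theta_H(\xi+\lambda,\eta)e^{-i\zeta\cdot\lambda}$ is smooth off $\Lambda^*$. Near $0$ it has the form
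$$\widehat\Theta_\xi(\zeta)=\text{(smooth)}+c_\eta(\zeta)\,\tau_\xi(\zeta),\qquad \tau_\xi(\zeta)=\int e^{i\zeta\cdot y}e_\zeta(y)\,dq_\xi(y).$$
Here $\tau_\xi$ is smooth, independent of $\eta$, and positive at $0$. The same holds with the point $0\in\R^d$ in place of $\xi$.

Choose a smooth $\Lambda^*$-periodic function $\psi(\zeta)=\sum_\mu\psi_\mu e^{i\zeta\cdot\mu}$ which equals $\tau_\xi/\tau_0$ near $0$. Then $\widehat\Theta_\xi-\psi\widehat\Theta_0$ is smooth everywhere, so its Fourier coefficients decrease rapidly. Taking real parts completes the proof.
\end{proof}

\section{Equivalence of measures and the shape of horospheres}\label{S:const}

In this section we prove the following.

\begin{proposition}\label{P:const}
The matrix $A(\xi)$ does not depend on $\xi$ in each of the following cases:
\begin{itemize}
\item[(a)] $\nu_V$ and $\kappa_F$ are not mutually singular;
\item[(b)] $\nu_H$ and $\kappa_F$ are not mutually singular, and $F=0$ or $d\geq3$;
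\item[(c)] $\nu_H$ and $\nu_V$ are not mutually singular.
\end{itemize}
\end{proposition}

Let $\cR\subset\Sym$ be the span of the matrices $A(\xi)-A(0)$. We must show that $\cR=0$. Every direction in $\R^d$ is a limit of directions of lattice vectors. So an asymptotic expansion in continuous homogeneous functions which vanishes along a coset of $\Lambda$ vanishes term by term.

\begin{proof}[Proof of Proposition \ref{P:const}(a)]
By Lemma \ref{L:currents}, $\Theta_V/\Theta_F$ is constant when $|\xi-\eta|$ is large. The two exponents $h$ must then agree, and the quotient has the form \eqref{E:form} with $h=0$ and $\varepsilon=1$.

Apply Lemma \ref{L:expansion} to this quotient at $(\xi+\lambda,\eta)$, and let $\lambda\to\infty$. The first order shows that $b$ is constant. The second shows that $Q=0$, and the third that the cubic parts of $E_\xi$ and $E'_\eta$ cancel. The fourth shows that $\tr(rSrS)$ is the sum of a function of $(\xi,k)$ and a function of $(\eta,k)$.

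Taking a difference in both $\xi$ and $\eta$, we get $\tr(aR_\theta aR_\theta)=0$ for $a=A(\xi)-A(0)$ and all unit $\theta$. If $\theta$ is an eigenvector of $a$, this reads $\tr a^2=0$.
\end{proof}

In the other two cases, $\Theta_H$ is proportional to a kernel $\Theta$ of the form \eqref{E:form}, with $h\geq d/2$, when $|\xi-\eta|$ is large. For $m\in\Sym$, put
$$\widetilde m=(h+1)m-\tfrac12(\tr m)I.$$
Since $(\tr m)^2\leq d\tr m^2$ and $h\geq d/2$,
\begin{equation}\label{E:pos}
\tr(m\widetilde m)\geq\tr m^2.
\end{equation}

\begin{lemma}\label{L:obstruction}
In cases \textup{(b)} and \textup{(c)}, the vector $b$ is constant. Moreover, for every $a\in\cR$ there is $m\in\Sym$ such that, with $\delta=a-\widetilde m$,
\begin{equation}\label{E:star}
\varepsilon\tr(aR_\theta aR_\theta)-\tfrac h2\tr(mR_\theta\widetilde mR_\theta)+2h\,\delta\theta\cdot R_\theta\delta\theta=0
\end{equation}
for every unit vector $\theta$. In case \textup{(b)} with $F=0$, we have $\delta=0$.
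\end{lemma}

\begin{proof}
Let $T$ be a finite linear combination of the signed measures $\delta_\xi-\sum_\mu\psi_\mu\delta_\mu$ given by Proposition \ref{P:interp}. Let $T'$ be any finitely supported signed measure. Write $\langle\cdot\rangle$ and $\langle\cdot\rangle'$ for the integrals against $T$ and $T'$. Then
\begin{equation}\label{E:null}
\iint\Theta_H(\xi+\lambda,\eta)\,dT(\xi)\,dT'(\eta)=O(|\lambda|^{-N})\qquad\text{for all }N.
\end{equation}
The part of $T$ where $|\xi|>|\lambda|/4$ is negligible. On the rest, we exponentiate Lemma \ref{L:expansion} with $y=\lambda+\xi-\eta$, and expand in Taylor series about $\lambda$.

Give weight $1$ to $\xi$ and $b(\xi)$, weight $2$ to $A(\xi)$ and $Q(\xi)$, and weights $3$ and $4$ to the coefficients of $E_\xi$. Do the same for $\eta$. A term of weight $i$ in $\xi$ and $j$ in $\eta$ is homogeneous of degree $-2h-i-j$ in $\lambda$. By \eqref{E:null}, the integrals of the terms of each total weight add up to zero. Below, $\Phi=e^{-hL}$, $k$ and $r$ are evaluated at $\lambda$. Note that $\nabla\Phi=-h\Phi k$.

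\emph{Weight one.} Take $T'$ to be a point mass. Total weights $0$ and $1$ give
$$\langle1\rangle=0,\qquad \langle b\rangle=-h\langle\xi\rangle.$$
Next take $T'$ with $\langle1\rangle'=0$. In total weight $2$, only the terms of weight $(1,1)$ survive. By \eqref{E:exp2}, their sum is
$$-\Hess\Phi\big(\langle\xi\rangle,\langle\eta\rangle'\big)+\langle\eta\rangle'\cdot\nabla\big(\Phi\,\langle b\rangle\cdot k\big)+\langle\xi\rangle\cdot\nabla\big(\Phi\,\langle b\rangle'\cdot k\big)-\Phi\,(\langle b\rangle\cdot k)(\langle b\rangle'\cdot k).$$
Since $\Phi\,\langle b\rangle\cdot k=\langle\xi\rangle\cdot\nabla\Phi$, this equals $\Phi\,\langle\xi\rangle\cdot r\langle b\rangle'$.

Let $T$ be the measure associated with a single point $\xi$, and let $T'=\delta_\xi-\delta_0$. Then $\langle b\rangle=\langle b\rangle'=b(\xi)-b(0)$, and we get $\langle b\rangle\cdot R_\theta\langle b\rangle=0$ for all $\theta$. Taking $\theta$ parallel to $\langle b\rangle$ shows that $b$ is constant. Consequently $\langle\xi\rangle=0$ for every $T$, and \eqref{E:exp4} applies.

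\emph{Weight two.} Given $a\in\cR$, choose $T$ with $\langle A\rangle=a$, and put $m=\langle\xi\xi^T\rangle$. By \eqref{E:rules}, $\tr(m\Hess\Phi)=h\Phi\,\widetilde m(k)$. When $T'$ is a point mass, total weight $2$ gives
\begin{equation}\label{E:Q}
\tfrac12\tr(m\Hess\Phi)+\Phi\,\langle Q\rangle(k)=0,\qquad\text{that is,}\qquad\langle Q\rangle=-\tfrac h2\widetilde m.
\end{equation}
For the kernel $\Theta_0$ we have $Q=-\frac h2A$ by Proposition \ref{P:kernels}(a), so $\delta=0$ in that case.

Now choose $T'$ with the same projection to $\R^d/\Lambda$ as $T$, and with vanishing moments of orders $0$, $1$ and $2$. This can be arranged by adding a measure of total mass zero supported on $\Lambda$. Then $\langle A\rangle'=a$ and $\langle Q\rangle'=\langle Q\rangle$. Write $q$ for the latter matrix. In total weight $4$, only the terms of weight $(2,2)$ survive. By \eqref{E:exp4}, their sum is
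$$\tfrac12\tr\big(m\Hess(\Phi\,q(k))\big)+\Phi\big[q(k)^2+4qk\cdot rak+h\,ak\cdot rak+\varepsilon\tr(rara)\big].$$
Using \eqref{E:rules} twice, we have
$$\tfrac12\tr\big(m\Hess q(k)\big)=\tr(mrqr)+\big((\tr m)k-2mk\big)\cdot rqk.$$
The Leibniz rule and \eqref{E:Q} therefore show that the first term of the sum equals
$$\Phi\big[-q(k)^2+\tr(mrqr)-2\widetilde mk\cdot rqk\big].$$
Substituting $q=-\frac h2\widetilde m$, we obtain
$$-\tfrac h2\tr(mr\widetilde mr)+h\,\delta k\cdot r\delta k+\varepsilon\tr(rara)=0.$$
Since $r=\frac12|k|^2R_\theta$ with $\theta=k/|k|$, this is \eqref{E:star}.
\end{proof}

For unit $\theta$ we have
\begin{equation}\label{E:refl}
\begin{split}
\tr(aR_\theta a'R_\theta)&=\tr(aa')-4a\theta\cdot a'\theta+4a(\theta)a'(\theta),\\
\delta\theta\cdot R_\theta\delta\theta&=|\delta\theta|^2-2\delta(\theta)^2.
\end{split}
\end{equation}
We make \eqref{E:star} homogeneous of degree $4$ in $\theta$, and restrict it to the cone $\mathcal N=\{\theta\in\mathbb C^d:\theta\cdot\theta=0\}$. This yields
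\begin{equation}\label{E:cone}
\varepsilon\,a(\theta)^2=\frac h{2(h+1)}\,\widetilde m(\theta)^2+h\,\delta(\theta)^2\qquad\text{on }\mathcal N.
\end{equation}
A quadratic form vanishes on $\mathcal N$ only if its matrix is scalar. The cone is irreducible for $d\geq3$, and it is a pair of conjugate lines for $d=2$.

\begin{proof}[Proof of Proposition \ref{P:const}(b)]
Here $\varepsilon=0$. Suppose first that $F=0$, so that $\delta=0$. Taking $\theta$ to be an eigenvector of $m$ in \eqref{E:star} gives $\tr(m\widetilde m)=0$. By \eqref{E:pos}, $m=0$, and so $a=0$.

Suppose now that $d\geq3$. By \eqref{E:cone} and irreducibility, $\widetilde m+ic\,\delta$ is scalar for some real $c\neq0$. So $\widetilde m$ and $\delta$ are both scalar, say $\delta=\gamma I$. Then \eqref{E:star} reads $\tr(m\widetilde m)+4\gamma^2=0$. Hence $m=\delta=0$, and again $a=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:const}(c)]
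Here $\varepsilon=1$ and $h=d$. We first show that each $a\in\cR$ has at most two distinct eigenvalues. The equation
$$(1+s)^2=\frac{d}{2(d+1)}s^2+d$$
has two real roots $s_1,s_2$. Since $a=\widetilde m+\delta$, equation \eqref{E:cone} says that the product of the forms $(\widetilde m-s_i\delta)(\theta)$ vanishes on $\mathcal N$. Both forms are real, so one of them vanishes on all of $\mathcal N$, even if $d=2$.

Thus, modulo scalar matrices, $\widetilde m=s\delta$ and $a=(1+s)\delta$ for a root $s$. The first two terms of \eqref{E:star} then add up to $d\tr(\delta R_\theta\delta R_\theta)$ plus a constant. By \eqref{E:refl}, the left side of \eqref{E:star} is $-2d|\delta\theta|^2$ plus a constant. Hence $\delta^2$ is scalar, and the claim follows.

Suppose that $\cR\neq0$. Differentiate \eqref{E:div} at $k=0$. Since $b$ is constant, the Fourier coefficients of $A$ satisfy $\widehat A(w)w=0$ for $w\neq0$. One of these coefficients is nonzero, and its real and imaginary parts lie in $\cR$. So $\cR$ contains a nonzero singular matrix $a$.

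If $d=2$, then $a$ has rank one. The corresponding $\delta$ is not scalar but has scalar square, so $\tr\delta=0$. Hence $\tr a=\tr\widetilde m=2\tr m$. Averaging \eqref{E:star} over the circle gives $\frac12(\tr a)^2-\frac14(\tr a)^2=0$, which is impossible for a symmetric matrix of rank one.

If $d\geq3$, we use that $\cR$ is invariant under conjugation by $SO(d)$, by Lemma \ref{L:invariance} in the appendix. Since $\cR$ contains a nonscalar matrix, it contains the irreducible module of traceless matrices. Some of these have three distinct eigenvalues, a contradiction.
\end{proof}

\section{Rigidity}\label{S:rigid}

\begin{proposition}\label{P:rigid}
If $A$ is constant, then $M$ has constant curvature.
\end{proposition}

We use the following finite volume form of the theorem of Besson--Courtois--Gallot \cite{BCG}. It is due to Boland--Connell--Souto \cite{BCS} and Storm \cite{St}.

\begin{theorem}\label{T:volume}
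Let $M$ and $M_0$ be complete oriented manifolds of finite volume and dimension $n\geq3$, with $M_0$ of curvature $-1$. Suppose there is a proper map $M\to M_0$ of degree $\pm1$. Let $h_{\mathrm{vol}}$ be the exponential growth rate of the volume of balls in the universal cover of $M$. Then
$$h_{\mathrm{vol}}^n\Vol(M)\geq(n-1)^n\Vol(M_0),$$
and equality implies that $M$ is homothetic to $M_0$.
\end{theorem}

For $v\in T^1X$, let $U(v)$ and $V(v)$ be the Hessians on $v^\perp$ of the Busemann functions of $v^-$ and $v^+$. The unstable and stable bundles $E^u$ and $E^s$ are the graphs of $U$ and $-V$.

\begin{lemma}\label{L:smooth}
If $A$ is constant, then $U$ and $V$ are uniformly smooth on $T^1X$.
\end{lemma}

\begin{proof}
Put $Z=(U+V)^{-1}$, a bounded continuous tensor. Let $J_s$ be the differential of the map induced by $g^s$ on unstable horospheres, so that $J'=UJ$. The Riccati equations for $U$ and $V$ give $(J^{-1}ZJ^{-T})'=-(J^TJ)^{-1}$. Therefore
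\begin{equation}\label{E:affine}
Z(g^sv)=J_s\Big(Z(v)-\int_0^s(J_\rho^TJ_\rho)^{-1}d\rho\Big)J_s^T.
\end{equation}

Consider the vectors with $v^-=p$. By Lemma \ref{L:leaves}, $Z=\frac12I-A$ on $\Sigma_1$. By \eqref{E:affine}, $Z$ is then parallel on every horosphere $\{t=c\}$ with $c\geq1$.

Let $M_j(s)$ be the supremum of $|\nabla^jZ|$ on the horosphere $\{t=e^{-s}\}$, where $\nabla$ is its intrinsic connection. We have $\|J_1\|\leq e^{\sigma_1}$ and $\|J_1^{-1}\|\leq e^{-\sigma_0}$. Differentiating \eqref{E:affine} $N$ times and using (R1), we get
$$M_N(s+1)\leq e^{2\sigma_1-N\sigma_0}M_N(s)+C_N\Big(1+\sum_{j<N}M_j(s)\Big).$$
For $j<N$ and every $\epsilon>0$, interpolation gives $M_j\leq\epsilon M_N+C_\epsilon M_0$. So for $N>2\sigma_1/\sigma_0$ we have $M_N(s+1)\leq\vartheta M_N(s)+C$ with $\vartheta<1$. Hence all the $M_j$ are bounded.

The same bounds hold on horospheres centered at points of $\Gamma p$, which is dense in $\partial X$. By continuity of $Z$ and the Arzel\`a--Ascoli theorem, they hold on every unstable horosphere.

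Thus $V=Z^{-1}-U$ is uniformly smooth along strong unstable leaves. It is uniformly smooth along weak stable leaves by (R1). We now apply Journ\'e's lemma \cite{Jo}: a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth, with bounds depending only on these data. So $V$ is uniformly smooth, and so is $U(v)=V(-v)$.
\end{proof}

\begin{lemma}\label{L:Mobius}
If $A$ is constant, there is a homeomorphism $f:\partial X\to\partial\HH^n$ which preserves cross-ratios, and such that $f\times f$ is a symplectomorphism from $\G$ to the space $\G_0$ of geodesics of $\HH^n$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:smooth}, $E^u$ and $E^s$ descend to smooth transverse Lagrangian foliations of $\G$. Following Kanai \cite{Kan}, consider the pseudo-Riemannian metric $\omega(\cdot,\mathcal I\cdot)$, where $\mathcal I=1$ on $E^u$ and $\mathcal I=-1$ on $E^s$. Its Levi-Civita connection preserves $\omega$, $E^u$ and $E^s$. Its curvature $\Rm$ therefore vanishes on vectors from $E^u\cup E^s$, unless two of them lie in $E^u$ and two in $E^s$.

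We view $\Rm$ and $\nabla\Rm$ as flow-invariant tensors on $E^u\oplus E^s$ over $T^1X$. They are bounded, by Lemma \ref{L:smooth}.

Along a geodesic going up to $p$, the flow contracts $E^s$ inside $H$ exactly by $e^{-s}$. It acts on $E^u$ by duality. So a bounded invariant tensor vanishes on three vectors of $E^s$ and two of $E^u$. This gives $\nabla_Y\Rm=0$ for $Y\in E^s$, on all geodesics ending in $\Gamma p$. By density this holds everywhere. Reversing time, we conclude that $\nabla\Rm=0$.

As we go up in $H$, the tensors $U$ and $V$ converge uniformly to $I$. By Lemma \ref{L:smooth}, they converge with all derivatives. Along a vertical geodesic, take a parallel orthonormal frame to trivialize $E^s$, and use the dual frame of $E^u$. The components of $\Rm$ in these frames are constant, by invariance, and they converge to those of $\G_0$. So at some point of $\G$, the data $(\omega,E^u,E^s,\Rm)$ are isomorphic to those of $\G_0$.

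The space $\G_0$ is symmetric, hence complete. The space $\G$ is locally symmetric, and it is simply connected since $d\geq2$. By Cartan's theorem and analytic continuation \cite[Chapter VI, \S\S6--7]{KN}, there is a local isometry $\mathcal D:\G\to\G_0$ which preserves $\omega$ and both foliations.

The leaves are connected, so $\mathcal D(\xi,\eta)=(f(\xi),f'(\eta))$ for local homeomorphisms $f,f'$ between $d$-spheres. These are homeomorphisms, since $d\geq2$. As $f(\xi)\neq f'(\eta)$ whenever $\xi\neq\eta$, we have $f=f'$.

Finally, the logarithmic cross-ratio of $\xi,\xi',\eta,\eta'$ is the holonomy of the contact connection on $T^1X\to\G$ around a loop through $(\xi,\eta)$, $(\xi,\eta')$, $(\xi',\eta')$, $(\xi',\eta)$ whose sides lie in leaves (see \cite{Ha}). It equals the integral of $\omega$ over a spanning disc, so $f$ preserves it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:rigid}]
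The map $f$ conjugates $\Gamma$ to a group $\Gamma_0$ of M\"obius transformations. We use two results from \cite{Bi} about a cross-ratio preserving homeomorphism between boundaries of proper, geodesically complete $CAT(-1)$ spaces. It induces a canonical time-preserving conjugacy of the geodesic flows. It also extends to a coarsely surjective map which preserves distances up to an additive constant. Both apply here after a common rescaling.

The conjugacy is equivariant, so $\Gamma_0$ is discrete and $M_0=\HH^n/\Gamma_0$ is a manifold. The conjugacy covers a symplectomorphism, so it preserves the Liouville measure, and $\Vol(M_0)=\Vol(M)$. The extension of $f$ shows that $h_{\mathrm{vol}}=n-1$, because the volumes of unit balls in $X$ are bounded above and below.

Both manifolds are interiors of compact aspherical manifolds. Their boundary components are aspherical and carry the maximal parabolic subgroups \cite{Eb}. The isomorphism $\Gamma\to\Gamma_0$ matches these subgroups, so it is induced by a proper homotopy equivalence. After passing to orientable finite covers, this map has degree $\pm1$. Equality holds in Theorem \ref{T:volume}, and the result follows.
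\end{proof}

\begin{proof}[Proof of Theorems \ref{T:main} and \ref{T:Gibbs} and of Corollary \ref{C:Katok}]
In constant curvature and finite volume, $\nu_V$, $\kappa_0$ and $\nu_H$ are all the Lebesgue class, and the Liouville measure is the Bowen--Margulis measure. The remaining assertions of the two theorems follow from Propositions \ref{P:const} and \ref{P:rigid}.

By Otal--Peign\'e \cite{OP}, a probability measure of maximal entropy must be the normalized Bowen--Margulis measure. So if the Liouville measure has maximal entropy, then condition (4) of Theorem \ref{T:main} holds.
\end{proof}

\section{Appendix}

\subsection{Horizontal deviation of Brownian motion}

\begin{lemma}\label{L:tails}
There are $c,C>0$ with the following property. For Brownian motion started at a point $z$ with $t(z)\leq2$, the probability that $\pi$ moves by more than $\rho$ before the path reaches $\Sigma_2$ is at most $Ce^{-c\rho}$.
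\end{lemma}

\begin{proof}
Consider geodesic cones of half-angle $\pi/4$. The superharmonic barriers of \cite{AS} give a number $\ell$, depending only on the dimension and the pinching, such that Brownian motion started on the axis at distance $\ell$ from the vertex stays in the cone forever with probability at least $1/2$.

Take the vertex $z'$ at distance $\ell$ from $z$ in the direction of $p$, with the axis through $z$. Every geodesic from $p$ to a point of the cone passes within bounded distance of $z'$. The map $\pi$ is Lipschitz on each set $\{t\leq c\}$, and $t(z')\leq2e^\ell$. So $|\pi-\pi(z)|<\ell'$ on the cone, with $\ell'$ independent of $z$.

Thus $\pi$ moves by $\ell'$ with probability at most $1/2$. By the strong Markov property, it moves by $j\ell'$ before the path reaches $\Sigma_2$ with probability at most $2^{-j}$.
\end{proof}

\subsection{Symmetries of the space $\cR$}

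\begin{lemma}\label{L:invariance}
The span $\cR$ of the matrices $A(\xi)-A(0)$ is invariant under conjugation by $SO(d)$.
\end{lemma}

\begin{proof}
Fix $g\in\Gamma$ with $gp\neq p$, and put $\eta=g^{-1}p$. For $\xi$ near $p$, the geodesic from $\eta$ to $\xi$ has coordinates $(u_\eta(k),k)$ with $k$ small, and every small $k\neq0$ occurs. Put $r=\frac12|k|^2I-kk^T$.

The geodesics ending at $\xi$ satisfy $u+2k/|k|^2=u_\xi(-k)$. At the point $(u_\eta(k),k)$, their tangent plane is therefore $\{dk=-N\,du\}$, where
$$N=\big(r^{-1}+u_\xi'(-k)\big)^{-1}=r+rA(\xi)r+O(|k|^5).$$

Reversing geodesics and then applying $g$ is a smooth antisymplectic map of $\G$. It sends the geodesic from $\eta$ to $\xi$ to the vertical geodesic from $g\xi$. It sends the plane above to $\{du=-A(g\xi)\,dk\}$. Its action on Lagrangian planes thus gives $A(g\xi)=\Psi(k,N)$, where $\Psi$ is smooth near $(0,0)$ and $\mathcal J=\partial_N\Psi(0,0)$ is a linear automorphism of $\Sym$. Hence
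$$A(g\xi)=\Psi(k,r)+\mathcal J\big(rA(\xi)r\big)+O(|k|^5).$$

Project this identity to $\Sym/\cR$, where the left side is constant. The projection of the smooth function $\Psi(k,r(k))$ is then a constant plus $O(|k|^4)$. Let $\Psi_4$ be its quartic Taylor term. Replace $\xi$ by $\xi+\lambda$, and let $\lambda\to\infty$ in a direction $\theta$. We obtain
$$\Psi_4(\theta)+\tfrac14\mathcal J\big(R_\theta A(\xi)R_\theta\big)=0\qquad\text{in }\Sym/\cR$$
for all $\xi$ and $\theta$.

Subtracting the same identity for $\xi=0$ shows that $R_\theta\cR R_\theta\subset\mathcal J^{-1}\cR$. The two spaces have the same dimension, so $R_\theta\cR R_\theta$ does not depend on $\theta$. Thus $\cR$ is invariant under all products $R_\theta R_{\theta'}$, and these generate $SO(d)$.
\end{proof}

\end{document}
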